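# A potential function for the colored Jones polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula that recovers, from the colored Jones polynomials of a knot, the curve of irreducible $SL_2(\mathbf C)$ characters that branches off at a simple root of the Alexander polynomial. This proves one direction of the AJ conjecture for all such curves, and it recovers the hyperbolic volume whenever one of them contains the holonomy.

## 1. Introduction

The colored Jones polynomials $J_n$ of a knot have an expansion that begins with the inverse of the Alexander polynomial:
$$J_n=\sum_{k\ge0}\frac{P_k(T)}{\Delta(T)^{2k+1}}\,h^k\ \Big|_{T=e^{nh}},\qquad P_k\in\mathbf Q[T^{\pm1}],\quad P_0=1.\tag{1}$$
The first term is the Melvin–Morton–Rozansky conjecture, proved in [BG], and the rest is due to Rozansky [Ro]. Thus the $J_n$ detect the reducible representations of the knot group. The AJ conjecture [Ga] and the volume conjecture [MM] predict that they also detect irreducible ones. Our purpose is to extract irreducible representations from (1).

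Our starting point is Bigelow's state sum for $\Delta$ on a tangle with two endpoints [Bi]. In his dotted basis, a strand carries at most one dot, and a crossing moves dots by a Burau matrix. If a strand may carry any number of dots, the same matrix gives $1/\Delta$, and (1) is a perturbation of that sum. We study the perturbation where $\Delta$ vanishes.

The result is explicit. Replace $h^k$ in (1) by $s^{k+1}/(k+1)!$, and let $\mathcal S(y,T)$ be the compositional inverse of the resulting series in $s$. At a simple root of $\Delta$, all poles of $\mathcal S$ cancel. The nearby irreducible characters, with their meridian and longitude eigenvalues $m$ and $\ell$, are then given by
$$\partial_y\mathcal S=0,\qquad m^2=T,\qquad \log\ell=-T\partial_T\mathcal S .$$
The same holds at any root where the Alexander module is cyclic. There is no other hypothesis on the knot.

We deduce that the corresponding factors of the $A$-polynomial divide every recurrence for the $J_n$ at $q=1$. We also deduce that the $J_n$ determine a lower bound for the hyperbolic volume. The bound is exact when the canonical curve passes through a simple root.

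The AJ conjecture is known for special families, by methods that require control of the whole skein module [Le, LT, LZ]. For general knots, one direction is proved in [DG] for a recurrence built from a diagram, which is not known to be minimal. Our result applies to the minimal recurrence. The idea that (1) should determine contributions of irreducible representations appears conjecturally in [GGMW]. The existence of the curve at a simple root is due to [HPS].

Section 2 defines $\mathcal S$. Section 3 finds representations of the knot group inside the state sum, and Section 4 reduces the state sum to an integral in one variable. The theorems are in Section 5. The expansion around the Burau representation is Rozansky's. The passage from braidings to flat connections follows an idea of Kashaev and Reshetikhin [KR]. The plan of reading a normal form from the singularities of a trace is borrowed from inverse spectral theory [ISZ].

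## 2. Definition of the invariant

Let $K$ be an oriented knot with group $\pi$, meridian $\mu$ and preferred longitude $\lambda$. Normalize $\Delta$ to be symmetric, with $\Delta(1)=1$. Put $q=e^{h/2}$. Let $J_n$ be the invariant of the zero-framed knot colored by the $n$-dimensional irreducible representation of $U_h(sl_2)$, normalized to be one on the unknot. The right-handed trefoil has $J_2=q^{-2}+q^{-6}-q^{-8}$.

Write
$$R_k=P_k/\Delta^{2k+1},\qquad J=\sum_k R_k(T)h^k\in\mathbf Q(T)[[h]].$$
We also write $T=m^2$, so that $J_n$ is the value of $J$ at $m=q^n$. A power series in $m-1$ and $h$ is determined by its values at $m=q^n$ for $n\geq1$.

**Definition 2.1.** The *potential* of $K$ is the series $s=\mathcal S(y,T)$ obtained by solving
$$y=\sum_{k\ge0}R_k(T)\frac{s^{k+1}}{(k+1)!}.$$

It carries the same information as the sequence $J_n$. Its first terms are
$$\mathcal S=\Delta\,y-\frac{P_1}{2}\,y^2+\frac{3P_1^2-P_2}{6\Delta}\,y^3+\cdots.\tag{2}$$

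**Definition 2.2.** A root $\zeta$ of $\Delta$ is *cyclic* if a square presentation matrix of the Alexander module has corank one at $\zeta$.

Simple roots are cyclic, and so are all roots for a two-bridge knot. If $\zeta$ is cyclic then so is $\zeta^{-1}$.

Fix a cyclic root $\zeta=m_0^2$, and note that $\zeta\ne1$. We use the local coordinate $u$ given by
$$T=\zeta e^u,\qquad m=m_0e^{u/2}.$$
Let $\rho_0$ be the representation sending every meridian to $\operatorname{diag}(m_0,m_0^{-1})$, and let $\chi_0$ be its character. Let $\Lambda=\bigcup_k\mathbf C[[t^{1/k}]]$, and call an element of $\Lambda$ *small* if it vanishes at $t=0$.

**Definition 2.3.** A *deformation* is a representation $\rho\colon\pi\to SL_2(\Lambda)$ that equals $\rho_0$ at $t=0$, has $\rho(\mu)$ diagonal, and is irreducible over the fraction field of $\Lambda$.

For a deformation we have $\rho(\mu)=\operatorname{diag}(m,m^{-1})$ with $u$ small, and $\rho(\lambda)=\operatorname{diag}(\ell,\ell^{-1})$ for some $\ell$.

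## 3. An algebra of operators

Present $K$ as the closure of a braid $\beta$ with $r$ strands and writhe $w$. Write $\{k\}=q^k-q^{-k}$ and $[k]=\{k\}/\{1\}$. We use the universal $R$-matrix [Ka, Chapter XVII]
$$\mathcal R=q^{H\otimes H/2}\sum_k q^{k(k-1)/2}\frac{\{1\}^k}{[k]!}E^k\otimes F^k,$$
for which $F$ acts on a tensor product by $F\otimes1+q^{-H}\otimes F$. The Verma module $M$ has basis $1,p,p^2,\dots$, with
$$Fp^k=p^{k+1},\qquad Ep^k=[k][n-k]\,p^{k-1},\qquad Hp^k=(n-1-2k)\,p^k .$$
After division by $q^{(n-1)^2/2}$, a positive crossing sends $p^i\otimes p^j$ to
$$(q/m)^{i+j}\sum_k q^{2(i-k)(j+k)+k(k-1)/2}\begin{bmatrix}i\\k\end{bmatrix}\prod_{l=i-k+1}^{i}(mq^{-l}-m^{-1}q^{l})\;p^{j+k}\otimes p^{i-k}.\tag{3}$$
The formula for a negative crossing contains the same product, where again $i$ is the incoming label of the over-strand. All braiding matrices below have entries that are Laurent polynomials in $q^{1/2}$ and $m^{1/2}$. We may therefore treat $m$ as an indeterminate.

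Let $U$ be the operator on polynomials in $p_1,\dots,p_r$ given by $\beta$. It preserves degree and fixes $1$. On linear forms, at $h=0$, it is a matrix $B$. By (3), $B$ is diagonally conjugate to the unreduced Burau matrix with parameter $T^{-1}$. Delete the first row and column of $B$ to obtain $B'$. Then $1-B'$ presents the Alexander module, so it has corank one at $m_0$.

Let $\tau_N$ be the sum of the diagonal entries of $U$ on the monomials of degree $N$ in $p_2,\dots,p_r$. The following is standard; see [Ro, MW].

**Lemma 3.1.** *In $\mathbf Q[[m-1,h]]$ we have $J=(m/q)^{r-1-w}\sum_Nq^{-2N}\tau_N$.*

*Proof.* The terms of $\tau_N$ are labelings of the edges of a long knot, with both ends labeled $0$. Each label is at most the sum of the numbers $k$ at the crossings. By (3), $\tau_N$ has order at least $N/r$ in the ideal $(m-1,h)$, so the sum converges.

When $m=q^n$, a label that is at least $n$ can never drop below $n$. Thus only labels less than $n$ contribute. The sum is then the usual formula for $J_n$, with a factor $q^H$ on each closed strand and a correction for framing. ∎

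Let $\mathcal O=\mathbf C[m^{\pm1/2},(m-m^{-1})^{-1}]$, and put $\hat x_k=h\,\partial/\partial p_k$.

**Definition 3.2.** Let $W$ be the algebra of operators on $\mathcal O[[p,h]]$ that are formal sums of monomials $h^jp^\alpha\hat x^\gamma$ with coefficients in $\mathcal O$.

Give $p_k$ and $\hat x_k$ degree one, and $h$ degree two. The quotient $W/hW$ is the commutative ring $\mathcal O[[p,x]]$, and we write $\bar f$ for the image of $f$. Give $p_k$ *charge* $1$ and $x_k$ charge $-1$. A series of charge zero is *neutral*.

With $\nu=p\hat x$, the following operators on one copy of $M$ lie in $W$:
$$\kappa=q^{H/2}=(m/q)^{1/2}e^{-\nu/2},\qquad \xi=\{1\}^2E=\hat x\,\frac{e^{\nu/2}-e^{-\nu/2}}{\nu}\,(me^{-\nu/2}-m^{-1}e^{\nu/2}).$$
Let $V$ be the two-dimensional representation, with highest vector $v_+$ and with $v_-=Fv_+/\{1\}$. A $V$-strand passing to the right over an $M$-strand, or to the left under it, acts by the respective matrices
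$$L^+=\begin{pmatrix}\kappa&\kappa p\\0&\kappa^{-1}\end{pmatrix},\qquad L^-=\begin{pmatrix}\kappa&0\\\kappa^{-1}\xi&\kappa^{-1}\end{pmatrix}.$$
Modulo $h$, the matrix $L^-L^+$ has determinant one and trace $\kappa^2+\kappa^{-2}+\xi p=m+m^{-1}$. Also modulo $h$, a crossing of two $V$-strands just exchanges the factors.

Place a $V$-strand to the left of $\beta$. Moving it around the standard meridian $\mu_k$ of the $k$th strand gives
$$G_k=C_k^{-1}L_k^-L_k^+C_k,\qquad C_k=L^+_{k-1}\cdots L^+_1 .$$
We compose paths from right to left, and take $\mu=\mu_1$. Isotopies of braids give two facts.

- $UG_kU^{-1}$ is the word $\beta(\mu_k)$ in $G_1,\dots,G_r$, where $\beta$ acts by Artin's automorphism. The relations $\mu_k=\beta(\mu_k)$ present $\pi$.
- $U$ commutes with $L_r^+\cdots L_1^+$ and with $L_1^-\cdots L_r^-$.

**Lemma 3.3.** *The operators $Up_kU^{-1}$ lie in $W$.*

*Proof.* The off-diagonal entries of $L_k^-L_k^+$ begin with $mp_k$ and $(m-m^{-1})\hat x_k$. Conjugation by $C_k$ multiplies these terms by units and adds terms of smaller index. So the leading terms of the $2r$ off-diagonal entries of the $G_k$ form a basis for the linear forms.

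Hence $p_k$ is a convergent series in $h$ and these entries. Conjugation by $U$ replaces each entry by an off-diagonal entry of a word in the $G_k$. This is an element of $W$ without constant term, so the new series also converges in $W$. ∎

**Lemma 3.4.** *There is a neutral series $\Psi\in\mathcal O[[p,x,h]]$, vanishing at $p=x=0$, such that*
$$Ue^{p\cdot x/h}=e^{\Psi/h}.$$
*Let $\Psi_0=p^{\mathsf T}Bx+\cdots$ be its value at $h=0$, and put*
$$z^{\rm in}=(\partial_x\Psi_0,\,x),\qquad z^{\rm out}=(p,\,\partial_p\Psi_0).$$
*Then for $f,g\in W$,*
$$fUg\,e^{p\cdot x/h}=\big(\bar f(z^{\rm out})\,\bar g(z^{\rm in})+O(h)\big)\,e^{\Psi/h}.\tag{4}$$

*Proof.* Define $\Psi=h\log(Ue^{p\cdot x/h})$. It is neutral and has no constant term, and we must show it contains no negative powers of $h$. Write $Up_kU^{-1}=f_k(p,\hat x)$. Differentiating the definition gives
$$x\cdot\partial_x\Psi=\sum_kx_k\,f_k(p,\ \partial_p\Psi+h\partial_p)\,1 .$$
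The claim follows by induction on the degree in $x$.

For (4), note that $p^\alpha\hat x^\gamma$ acts on $e^{p\cdot x/h}$ as $x^\gamma(h\partial_x)^\alpha$, which commutes with $U$. On a power series times $e^{\Psi/h}$, the operators $h\partial_x$ and $h\partial_p$ multiply by $\partial_x\Psi_0$ and $\partial_p\Psi_0$, up to terms of order $h$. ∎

Now set $p_1=x_1=0$, and define a series in the remaining variables by
$$\Phi=\sum_{k\ge2}p_kx_k-\Psi_0 .$$
Its quadratic part is $p^{\mathsf T}(1-B')x$. A choice of $m_0^{1/2}$ embeds $\mathcal O$ in $\mathbf C[[u]]$.

**Lemma 3.5.** *Fix a small $u$. The formula $\rho(\mu_k)=\bar G_k(p,x)$ gives a bijection from the small critical points of $\Phi$ to the representations $\pi\to SL_2(\Lambda)$ that equal $\rho_0$ at $t=0$ and send $\mu$ to $\operatorname{diag}(m,m^{-1})$.*

*Proof.* Consider matrices over $\Lambda$ with determinant one and trace $m+m^{-1}$ that equal $\rho_0(\mu)$ at $t=0$. By Hensel's lemma they are parametrized by their off-diagonal entries. By the proof of Lemma 3.3, $z\mapsto(\bar G_k(z))$ is a bijection from small points $z=(z_1,\dots,z_r)$ to $r$-tuples of such matrices. The first matrix is diagonal exactly when $z_1=0$.

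Every small $z$ is $z^{\rm out}$ for a unique small $(p,x)$, since $B$ is invertible. By (4), $\bar G_k(z^{\rm in})$ is the word $\beta(\mu_k)$ in the $\bar G_j(z^{\rm out})$. So our representations correspond to the solutions of
$$z^{\rm in}=z^{\rm out},\qquad z_1^{\rm out}=0.$$
At such a solution both points equal $(p,x)$, and this is a critical point of $\Phi$.

Conversely, a critical point has $z_k^{\rm in}=z_k^{\rm out}$ for $k\ge2$. Apply (4) to the two products that commute with $U$. It follows that $\bar L_1^\pm$ take the same values at $z_1^{\rm in}$ and $z_1^{\rm out}$. Since $p_1=x_1=0$, both matrices are diagonal. Thus $z_1^{\rm in}=z_1^{\rm out}=0$. ∎

**Lemma 3.6.** *At a small critical point, $\rho(\lambda)v_+=e^{-\partial_u\Phi}\,v_+$.*

*Proof.* Let $M^+$ and $U^+$ be obtained from $M$ and $U$ by replacing $m$ with $qm$, that is, $u$ with $u+h$. There is a module map $\iota\colon M^+\to V\otimes M$ given by
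$$\iota(p^k)=F^k(v_+\otimes1)=q^{-k}v_+\otimes p^k+\{k\}\,v_-\otimes p^{k-1}.$$
It is a column vector with entries in $W$, and $\bar\iota(0)=v_+$.

Add a parallel $V$-strand on the left of every strand of $\beta$, and let $\tilde U$ be the resulting operator. Naturality of the braiding gives
$$\tilde U\,\iota^{\otimes r}=(mq^{-1/2})^w\,\iota^{\otimes r}U^+ .$$
The scalar comes from the normalization of (3), since $q^{n^2/2}/q^{(n-1)^2/2}=mq^{-1/2}$.

Isotope the doubled braid into three parts. First the $V$-strands move to the far left. Then $\beta$ acts on the $M$-strands. Finally the $V$-strands move while the $M$-strands stay vertical. Thus $\tilde U=YUY'$, where $Y$ and $Y'$ are matrices over $W$.

Apply both sides to $e^{p\cdot x/h}$ and use (4). At a critical point $z$ we obtain
$$\bar Y(z)\,\bar Y'(z)\bigotimes_k\bar\iota(z_k)=m^we^{\partial_u\Psi_0}\bigotimes_k\bar\iota(z_k).$$
The matrices $\bar L_k^\pm(z)$ define a flat bundle with holonomy $\rho$. The operator $\bar Y\bar Y'$ is the tensor product of its parallel transports along the $r$ parallel arcs. So each arc takes one vector $\bar\iota(z_k)$ to a multiple of another, and the product of these multiples is $m^we^{\partial_u\Psi_0}$.

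The arcs join up to form the blackboard longitude $\lambda\mu^w$. Therefore $\rho(\lambda\mu^w)$ has this eigenvalue on $\bar\iota(z_1)=v_+$. Finally, $\rho(\mu)v_+=mv_+$ and $\partial_u\Phi=-\partial_u\Psi_0$. ∎

## 4. An integral in one variable

We first write $J$ as a formal Gaussian integral. Let $\langle\,\cdot\,\rangle$ be given by Wick's rule, with
$$\langle x_ip_j\rangle=h\,\big((1-B')^{-1}\big)_{ij},\qquad \langle x_ix_j\rangle=\langle p_ip_j\rangle=0.$$
Let $\Phi_{\ge4}$ be $\Phi$ without its quadratic part.

**Lemma 4.1.** *There is a neutral unit $a\in\mathcal O[[p,x,h]]$ such that*
$$J=\det(1-B')^{-1}\big\langle e^{-\Phi_{\ge4}/h}\,a\big\rangle .$$

*Proof.* Let $\langle\,\cdot\,\rangle_0$ be Wick's rule with $B'$ replaced by zero, so that $\langle p^\alpha x^\gamma\rangle_0=\delta_{\alpha\gamma}\,\alpha!\,h^{|\alpha|}$. Applied to the part of $e^{\Psi/h}$ of degree $N$ in $p$, at $p_1=x_1=0$, it gives $\tau_N$. The factor $q^{-2N}$ replaces $p$ by $e^{-h}p$, which multiplies $e^{\Psi/h}$ by a neutral unit. So Lemma 3.1 says that
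$$J=\big\langle e^{p^{\mathsf T}B'x/h}\,e^{-\Phi_{\ge4}/h}\,a\big\rangle_0$$
for a neutral unit $a$, where the terms are summed by degree in $p$.

The coefficient of $h^k$ involves only the part of $e^{-\Phi_{\ge4}/h}a$ of degree $2k$. This is a polynomial $f$ in $p$, $x$ and $h^{\pm1}$. The Gaussian identity
$$\big\langle e^{p^{\mathsf T}B'x/h}f\big\rangle_0=\det(1-B')^{-1}\langle f\rangle$$
holds as a series in $B'$. At $m=1$ the matrix $B$ permutes the strands cyclically, so $B'$ is nilpotent. The series therefore converges $(m-1)$-adically. Thus the coefficients of $h^k$ on the two sides of the lemma are rational functions with the same expansion at $m=1$. ∎

From now on we expand in $u$. Suppose $S\in I\,\mathbf C[[I,u]]$ and $S'(0,u)\neq0$, where a prime denotes $\partial/\partial I$. Then $S'$ is a unit in $\mathbf C((u))[[I,h]]$. So every element $b$ of that ring can be written uniquely as
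$$b=S'f-hf'.$$

**Definition 4.2.** Let $\mathcal L_S(b)=f|_{I=0}\in\mathbf C((u))[[h]]$.

This is the expansion of $h^{-1}\int_0e^{-S/h}\,b\,dI$ at its endpoint.

Since $1-B'$ has corank one at $u=0$, we can make linear changes of $p$ and of $x$ over $\mathbf C[[u]]$ so that the quadratic part of $\Phi$ becomes
$$\delta(u)\,p_0x_0+Q(\eta),\qquad\delta\neq0 .$$
Here $\eta$ denotes the other variables, and $Q$ is a constant nondegenerate quadratic form. The equation $\partial_\eta\Phi=0$ has a unique formal solution $\eta=\eta^*(p_0,x_0,u)$. It respects charge and has order at least three in $p_0,x_0$. Since $\Phi$ is neutral, we can write
$$\Phi(p_0,x_0,\eta^*)=S(I,u)=\delta I+O(I^2),\qquad I=p_0x_0 .\tag{5}$$

**Lemma 4.3.** *For this $S$, we have $J=\mathcal L_S(b)$, where $b$ is a unit in $\mathbf C[[I,u,h]]$.*

*Proof.* In Lemma 4.1, apply Wick's rule to $\eta$ first. Formal Gaussian integration is invariant under translation, so we may replace $\eta$ by $\eta^*+\eta$. Then $\Phi$ becomes $S+Q(\eta)+\Theta$, where every term of $\Theta$ has degree at least four and is at least quadratic in $\eta$.

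Each pair of $\eta$ variables contributes a factor $h$. Thus $\langle e^{-\Theta/h}a\rangle_\eta$ converges and contains no negative powers of $h$. It is neutral, and its constant term is a unit. Multiply it by the unit $\delta/\det(1-B')$ and call the result $b$. Then
$$J=\delta^{-1}\big\langle e^{-(S-\delta I)/h}\,b\big\rangle,\qquad\langle I^j\rangle=j!\,(h/\delta)^j .$$
On monomials one checks that $\delta^{-1}\langle\delta g-hg'\rangle=g(0)$. Take $g=e^{-(S-\delta I)/h}f$, where $b=S'f-hf'$. ∎

The next lemma removes the poles in $u$. It holds for any $S$ as in Definition 4.2.

**Lemma 4.4.** *Let $b=\sum b_kh^k$ and $\mathcal L_S(b)=\sum c_kh^k$. Then*
$$\sum_kc_k\frac{S(I)^{k+1}}{(k+1)!}=\sum_k\int_0^I\frac{(S(I)-S(v))^k}{k!}\,b_k(v)\,dv.\tag{6}$$
*In particular, if $b\in\mathbf C[[I,u,h]]$ and $\mathcal L_S(b)=0$, then $S'$ divides $b_0$ in $\mathbf C[[I,u]]$.*

*Proof.* Over $\mathbf C((u))$, the series $S$ is a coordinate. So it suffices to check (6) for $b=h^kS^jS'$. Induction on $j$ gives $\mathcal L_S(b)=j!\,h^{j+k}$. Both sides of (6) are then $j!\,S^{j+k+1}/(j+k+1)!$.

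Now suppose $b\in\mathbf C[[I,u,h]]$. The $k$th term on the right of (6) lies in $I^{k+1}\mathbf C[[I,u]]$. Its derivative is $b_0$ when $k=0$, and is a multiple of $I^kS'$ otherwise. If the left side vanishes, differentiating gives the last statement. ∎

## 5. The main results

**Theorem 5.1.** *Let $K$ be a knot, and let $\zeta$ be a cyclic root of its Alexander polynomial.*

*(a) No coefficient of the potential has a pole at $\zeta$. Thus $\mathcal S\in\mathbf C[[y,u]]$.*

*(b) The characters of deformations are in bijection with the small solutions $(y,u)$ of*
$$\partial_y\mathcal S(y,u)=0,\qquad y\ne0 .$$
*The eigenvalues of the meridian and longitude are*
$$m=m_0e^{u/2},\qquad\ell=e^{-\partial_u\mathcal S(y,u)} .$$

*Proof.* Apply (6) to the identity $J=\mathcal L_S(b)$ of Lemma 4.3. The left side is the series $y$ of Definition 2.1, evaluated at $s=S(I,u)$. The right side lies in $\mathbf C[[I,u]]$ and is $I$ times a unit. So $y$ and $I$ differ by a change of coordinate over $\mathbf C[[u]]$, and
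$$\mathcal S(y,u)=S(I,u).$$
This proves (a). It also allows us to prove (b) with $S$ and $I$ in place of $\mathcal S$ and $y$. Indeed, at a critical point, $\partial_u\mathcal S=\partial_uS=\partial_u\Phi$.

By Lemma 3.5 and (5), the representations we must consider correspond to the small solutions of
$$p_0S'=x_0S'=0 .$$
Such a representation is reducible exactly when all the $\bar G_k$ are upper triangular or all are lower triangular. Our changes of variable respect charge, so this happens exactly when $x_0=0$ or $p_0=0$. Hence the deformations are the solutions with $I\neq0$ and $S'=0$. Every small $I$ can be written as $p_0x_0$ with both factors small.

Traces are neutral, so the character depends only on $(I,u)$. Conversely, two deformations with the same character have the same $u$ and are conjugate by a diagonal matrix. The function $I$ is a neutral series in the off-diagonal entries of the $\bar G_k$, so it agrees on the two. The formula for $\ell$ is Lemma 3.6. ∎

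At a simple root, put $c=\zeta\Delta'(\zeta)$. By (2), the solutions form one smooth arc, on which
$$u=\frac{P_1(\zeta)}{c}\,y+O(y^2),\qquad\log\ell=-c\,y+O(y^2).\tag{7}$$
For the right-handed trefoil, $P_1=\Delta^2-1$ and $c^2=-3$. So $\log\ell=-3u+\cdots$, in agreement with the known relation $\ell m^6=-1$.

For the figure-eight knot, $P_1=0$, $P_2=\Delta^2-2\Delta$ and $c^2=5$. So $\Delta=-y^2+\cdots$ and $\ell+\ell^{-1}=2-5\Delta+\cdots$. The known relation is $\ell+\ell^{-1}=2-5\Delta+\Delta^2$.

Next we pass from formal arcs to the character variety.

**Lemma 5.2.** *Let $\chi$ be a formal arc of characters that starts at $\chi_0$ and is generically irreducible. Then $\chi$ is the character of a deformation.*

*Proof.* The fraction field of $\Lambda$ is algebraically closed. So $\chi$ is the character of an irreducible representation $\rho$ over that field. We may assume that $\rho(\mu)=\operatorname{diag}(m,m^{-1})$, with $m=m_0$ at $t=0$.

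The diagonal entries of $\rho(\gamma)$ are combinations of $\chi(\gamma)$ and $\chi(\mu\gamma)$ with denominator $m-m^{-1}$. So they lie in $\Lambda$, and at $t=0$ they agree with those of $\rho_0(\gamma)$. Applying this to $\mu_j\mu_k$ shows that every product $\rho(\mu_j)_{12}\,\rho(\mu_k)_{21}$ is small. Conjugate by a diagonal matrix so that the least orders in $t$ of the upper and lower entries are equal. Both orders are then positive. ∎

**Definition 5.3.** A component of the $SL_2(\mathbf C)$ character variety is *attached at $\zeta$* if it contains an irreducible character and also $\chi_0$, for some choice of $m_0$. Its *eigenvalue set* consists of the pairs $(m,\ell)$ of eigenvalues of $\rho(\mu)$ and $\rho(\lambda)$ on a common eigenvector, as $\rho$ ranges over the component.

The $A$-polynomial is the equation of the one-dimensional eigenvalue sets of all components [CCGLS]. The sequence $J_n$ always satisfies a nontrivial recurrence [GL]. The AJ conjecture, in its original form [Ga], says that the minimal recurrence at $q=1$ cuts out the same curve as the $A$-polynomial. Here the line $\ell=1$ is included, and lines on which $m$ is constant are ignored.

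**Theorem 5.4.** *Let $K$ be a knot. Suppose $c_0,\dots,c_d$ are Laurent polynomials in two variables such that*
$$\sum_jc_j(q,q^n)\,J_{n+j}=0\qquad\text{for all }n\ge1 .$$
*Then $\alpha(m,\ell)=\sum_jc_j(1,m)\,\ell^j$ vanishes on the eigenvalue set of every component attached at a cyclic root.*

*Proof.* The series $\sum_jc_j(q,m)J(q^jm,h)$ vanishes at every $m=q^n$, so it is zero. Its coefficients are rational functions of $m$, and we expand them in $u$.

By Definition 2.1 and (6), we have $J=\mathcal L_{\mathcal S}(1)$. That is, $J=f|_{y=0}$, where $\mathcal S'f-hf'=1$ and a prime now denotes $\partial_y$. Put
$$\epsilon_j=\exp\Big(-\frac{\mathcal S(y,u+jh)-\mathcal S(y,u)}h\Big),\qquad g=\epsilon_j\,f(y,u+jh,h).$$
Then $\mathcal S'g-hg'=\epsilon_j$, so $J(q^jm,h)=\mathcal L_{\mathcal S}(\epsilon_j)$. Therefore
$$\mathcal L_{\mathcal S}\Big(\sum_jc_j\epsilon_j\Big)=0 .$$
By Theorem 5.1(a), $\epsilon_j$ lies in $\mathbf C[[y,u,h]]$, and at $h=0$ it equals $e^{-j\partial_u\mathcal S}$. By Lemma 4.4, $\partial_y\mathcal S$ divides $\alpha(m,e^{-\partial_u\mathcal S})$. By Theorem 5.1(b), $\alpha(m,\ell)=0$ for every deformation.

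Now let $X$ be attached at $\zeta$. Let $\tilde X$ be a component of the variety of triples $(\chi,m,\ell)$ with $\chi\in X$. It maps onto $X$, so it contains a point $(\chi_0,m_0^{\pm1},1)$. Replacing $\zeta$ by $\zeta^{-1}$ if necessary, we take the sign to be positive. If $\alpha$ did not vanish on $\tilde X$, some generically irreducible formal arc from this point would have $\alpha\neq0$. This contradicts Lemma 5.2. ∎

Recurrences are often written for $[n]J_n$. Converting one to a recurrence for $J_n$ multiplies $\alpha$ by $m-m^{-1}$, which does not affect the conclusion.

By (7), a simple root always gives an eigenvalue curve other than $\ell=1$. Suppose then that $\Delta$ has a simple root, and that the $A$-polynomial without its factor $\ell-1$ is irreducible over $\mathbf Q$. It follows that this polynomial divides the minimal recurrence at $q=1$. For some knots we obtain both directions.

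**Corollary 5.5.** *The AJ conjecture, in the form above, holds for every two-bridge knot whose determinant is a prime power.*

The case of prime determinant is in [LZ].

*Proof.* Lê [Le, Theorem 1] proved that, for a two-bridge knot, the curve cut out by the minimal recurrence is contained in that of the $A$-polynomial, with the conventions above. It contains the line $\ell=1$, by the leading term of (1). So it suffices to show that every non-abelian component is attached.

Let $D$ be the determinant, and let $\mu,\mu'$ be the two meridian generators. Use the coordinates $v=\operatorname{tr}\rho(\mu)$ and $v'=\operatorname{tr}\rho(\mu^{-1}\mu')$. The abelian characters form the line $v'=2$. By [Ri], the other components are cut out by a polynomial $\phi\in\mathbf Z[v,v']$ that is monic of degree $(D-1)/2$ in $v'$ and satisfies $\phi(m+m^{-1},2)=\pm\Delta(m^2)$. The binary dihedral representations show that the roots of $\phi(0,v')$ are $2\cos(2\pi k/D)$ for $1\le k\le(D-1)/2$.

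Let $f$ be an irreducible factor of $\phi$ over $\mathbf Z$. Then $f(2,2)=\pm1$, since $\Delta(1)=1$. On the other hand, $\pm f(0,2)$ is a nonempty product of numbers $2-2\cos(2\pi k/D)$. These algebraic integers are not units, because $D$ is a prime power. So $f(v,2)$ is not constant, and the curve $f=0$ meets the abelian line. Its complex components are Galois conjugate, so each of them does. ∎

Finally we turn to volume. For a simple root $\zeta$ and a choice of $m_0$, let $C_\zeta\subset(\mathbf C^*)^2$ be the Zariski closure of the arc $(m(y),\ell(y))$ in (7). As we check below, this is a curve. The arc picks out a base point on its normalization. Put
$$\omega=2\big(\log|\ell|\;d\arg m-\log|m|\;d\arg\ell\big).$$

**Definition 5.6.** Let $\operatorname{vol}_J(K)$ be the supremum of $|\int_\gamma\omega|$ over all these curves and all paths $\gamma$ in their normalizations that start at the base point. If $\Delta$ has no simple root, let it be zero.

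This number depends only on the colored Jones polynomials of $K$.

**Theorem 5.7.** *For every hyperbolic knot,*
$$\operatorname{vol}_J(K)\le\operatorname{vol}(S^3\setminus K).$$
*Equality holds if a lift of the holonomy lies on a component attached at a simple root.*

*Proof.* We use the volume of a representation [CCGLS, Du, Fr]. It is a continuous function $\operatorname{Vol}$ of the character, and it vanishes on diagonal representations. Along a curve of characters it satisfies $d\operatorname{Vol}=\pm\omega$, with a fixed sign. It also satisfies $|\operatorname{Vol}|\le\operatorname{vol}(S^3\setminus K)$, with equality at the holonomy.

Let $\zeta$ be simple. By Theorem 5.1 and Lemma 5.2, the generically irreducible arcs from $\chi_0$ are all reparametrizations of one arc. So exactly one attached component $X$ contains $\chi_0$, and it is a curve. Let $\tilde X$ be the normalization of the curve of triples $(\chi,m,\ell)$ containing this arc. By (7), its map to $(\mathbf C^*)^2$ is not constant. Thus $C_\zeta$ is a curve, and $\tilde X$ dominates its normalization.

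The form $\omega$ is closed on this normalization. After a small perturbation, any path $\gamma$ from the base point lifts to a path in $\tilde X$ that starts over $\chi_0$. Then $\pm\int_\gamma\omega$ is the volume at the end of the lifted path. So the supremum of these integrals is the supremum of $|\operatorname{Vol}|$ on $X$. Both statements follow. ∎

The condition for equality holds whenever $\Delta$ has a simple root and the irreducible characters form a single component over $\mathbf Q$. Among hyperbolic knots satisfying the condition, the colored Jones polynomials determine the volume, and hence so do the finite type invariants.

These results do not prove the full AJ conjecture or the asymptotic formula of the volume conjecture. They say nothing about components that miss the abelian characters, and in particular nothing when $\Delta=1$. The cyclic hypothesis in Theorem 5.1(b) is also needed. For the granny knot, $\mathcal S$ is $\Delta y$ times a unit, although there are deformations with $u\ne0$.
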